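# On the Price of Bounded Weights in the Dense Model Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

The dense model theorem of Green, Tao, and Ziegler is the standard way to carry results about dense sets over to sparse sets such as the primes. However, its known proofs ask for pseudorandomness that is exponentially small in the desired accuracy, which costs a logarithm in applications. We show that this loss is necessary, and we determine the optimal form of the general theorem. Suppose that a majorant fools products of $k$ tests with error $\theta$, and that the model may take values in $[0,K]$. With $n=\min\{k,\log(1/\theta)\}$, the worst-case error of the best model is of order

$$\frac{1}{n\,\min\{\log(2K),\,n\}},$$

uniformly in all three parameters. We also show that an exponential loss persists for the Fourier, Gowers, and cut norms. On the integers, it persists under linear forms conditions of any fixed order, and for models that may be polynomially large. In particular, Gowers uniformity of the majorant alone does not yield a quasipolynomial dense model theorem.

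## 1 Introduction

Many theorems about sparse arithmetic sets are proved by transference. One starts from a function $f$ that is bounded by a pseudorandom majorant $\nu$, and replaces it with a bounded function $g$ that has nearly the same correlation with every relevant test. The method originates in Green (2005), Green and Tao (2008), and Tao and Ziegler (2008). The function $g$ is called a dense model of $f$.

Dense model theorems come in two forms. The general form allows an arbitrary family of bounded tests. Gowers (2010) and Reingold et al. (2008) proved it by convex duality. They obtain a model with error $\varepsilon$ when $\nu$ fools products of $\varepsilon^{-O(1)}$ tests with error $\exp(-\varepsilon^{-O(1)})$. The concrete forms fix a norm, such as the Fourier norm (Green 2005; Prendiville 2017), a cut norm (Conlon et al. 2015), or a Gowers norm.

The quantitative theory has three gaps. First, to our knowledge, it was not known whether the exponential loss is necessary, or what its correct exponent is. Existing lower bounds concern the computational version of the theorem, such as the number of queries in a reduction (Zhang 2011) and the need for majority gates (Impagliazzo and McGuire 2020).

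Second, applications rarely need $g\le 1$. Green's lemma gives a model bounded by a constant, and Teräväinen and Wang (2026) use models bounded by $2$. One would like to know how much accuracy can be bought by allowing a larger model.

Third, the concrete norms have structure that the general theorem ignores, and one may hope to use it. The exponential loss enters the bounds of Rimanić and Wolf (2017) for progressions in subsets of the primes. Teräväinen and Wang (2026) improve these bounds through a dense model theorem with quasipolynomial dependence, under a hypothesis on the correlations of $f$ with nilsequences. It is natural to ask whether pseudorandomness of the majorant is enough.

We answer these three questions. Theorem 1 gives the optimal error in the general theorem, up to absolute constants, for every bound on the model. Theorem 2 shows that an exponential loss is necessary on the integers as well. It does not determine the exact exponent in that setting.

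Section 2 defines the quantities of interest and the pseudorandomness assumptions. Section 3 reduces the general problem to one about polynomials. Section 4 states the main results, and Section 5 applies them to the three standard norms. All proofs are in the Supplementary Materials.

## 2 Target quantity and pseudorandomness assumptions

Write $x_+=\max\{x,0\}$, $e(x)=\exp(2\pi i x)$, and $[N]=\{1,\dots,N\}$. Throughout, $0<\theta\le 1/e$ and $L=\log(1/\theta)$. The letters $c$ and $C$ denote positive constants that may change between occurrences. They are absolute unless a dependence is shown by subscripts.

### 2.1 General test families

Let $X$ be a finite set, and let $\mathbb E$ denote the uniform average over $X$. Let $\mathcal F$ be a family of functions $X\to[-1,1]$ that contains the constant $1$. Put

$$\|h\|_{\mathcal F}=\sup_{\varphi\in\mathcal F}|\mathbb E\,h\varphi|.$$

**Assumption 1** (with parameters $k,\theta$). *The function $\nu:X\to[0,\infty)$ satisfies $|\mathbb E(\nu-1)\varphi_1\cdots\varphi_k|\le\theta$ for all $\varphi_1,\dots,\varphi_k\in\mathcal F$.*

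Since $1\in\mathcal F$, Assumption 1 also covers shorter products. For $K\ge1$, our target quantity is

$$\Delta(k,\theta,K)=\sup\ \min_{0\le g\le K}\|f-g\|_{\mathcal F}.$$

The supremum runs over all $X$ and $\mathcal F$, all $\nu$ that satisfy Assumption 1, and all $0\le f\le\nu$.

Some formulations assume $\mathbb Ef\le1$ and require $\mathbb Eg=\mathbb Ef$. This requirement costs at most a factor of two. Indeed, mixing $g$ with one of the constants $0$ or $K$ corrects its mean and moves it by $|\mathbb Ef-\mathbb Eg|\le\|f-g\|_{\mathcal F}$ in $L^1$.

### 2.2 The integers

For $h:[N]\to\mathbb R$, the Fourier norm is

$$\|h\|_u=\sup_{\beta\in\mathbb R}\Big|\frac1N\sum_{n\in[N]}h(n)e(\beta n)\Big|.$$

We use the following linear forms condition.

**Assumption 2** (with parameters $s,\theta$). *The function $\nu:[N]\to[0,\infty)$ satisfies*

$$\Big|\sum_{\mathbf n\in\Omega\cap\mathbb Z^D}\ \prod_{i=1}^{p}\{\nu(\psi_i(\mathbf n))-1\}\Big|\le\theta\,(2N+1)^D$$

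*whenever $1\le p,D\le s$ and the following hold:*

*(a) The maps $\psi_1,\dots,\psi_p:\mathbb Z^D\to\mathbb Z$ are affine. Their linear parts are nonzero, are pairwise non-proportional, and have coefficients of absolute value at most $s$.*

*(b) The set $\Omega\subseteq[-N,N]^D$ is convex, and $\psi_i(\Omega)\subseteq[1,N]$ for every $i$.*

The Gowers norm $\|h\|_{U^d[N]}$ is the $2^d$-th root of the average of $\prod_{\omega\in\{0,1\}^d}h(n+\omega\cdot\mathbf m)$ over the cubes contained in $[N]$. If $s\ge2^d$, Assumption 2 therefore gives the first inequality below. The second is standard for $d\ge2$:

$$\|\nu-1\|_{U^d[N]}\le C_d\,\theta^{1/2^d},\qquad \|h\|_u\le C_d\|h\|_{U^d[N]}.\tag{1}$$

## 3 Methods

### 3.1 Dual form of the bounded weighting problem

Finding a model is a convex program. We choose weights $g(x)\in[0,K]$ that balance every test against its value under $f$. The dual of this program involves only the positive part of one combination of tests. This observation underlies the proofs of Gowers (2010) and Reingold et al. (2008), and we record it as an identity.

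**Proposition 1.** *Let $\mathcal C$ be the closed convex hull of $\mathcal F\cup(-\mathcal F)$. For every $\nu\ge0$,*

$$\max_{0\le f\le\nu}\ \min_{0\le g\le K}\|f-g\|_{\mathcal F}=\max_{\varphi\in\mathcal C}\mathbb E(\nu-K)\varphi_+.$$

The proof shows that a hardest $f$ keeps the points where the optimal $\varphi$ is positive and discards the others. Thus an upper bound must control $\mathbb E\nu\varphi_+$ for all $\varphi$, while a lower bound needs only one $\varphi$.

### 3.2 Connection to classical polynomial approximation

Assumption 1 controls polynomials in $\varphi$. Since $\nu\ge0$, it is enough to find a polynomial that lies above $x_+$ and not far above $Kx_+$. Define

$$\rho(n,K)=\frac{1}{n\,\min\{\log(2K),\,n\}}.$$

**Proposition 2.** *Let $n\ge1$ be an integer and let $K\ge1$. Consider real polynomials $P$ of degree at most $n$ such that*

$$x_+\le P(x)\le Kx_++\eta\qquad(-1\le x\le1).\tag{2}$$

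*(a) There is such a polynomial with $\eta\le C\rho(n,K)$ whose coefficients have absolute sum at most $Ce^{n/2}$.*

*(b) Every such polynomial has $\eta\ge c\rho(n,K)$.*

For $K=1$, the order $1/n$ is Bernstein's (1914) theorem on the approximation of $|x|$. For large $K$, the polynomial can grow quickly to the right of the origin, which lets it turn more sharply there. Our construction uses a power of the kernel known from the Kaiser window (Kaiser and Schafer 1980).

## 4 Theoretical results

### 4.1 The optimal rate for general test families

**Theorem 1.** *Let $k\ge1$, $0<\theta\le1/e$, and $K\ge1$. Put $n=\min\{k,\log(1/\theta)\}$. Then*

$$c\,\rho(n,K)\le\Delta(k,\theta,K)\le C\,\rho(n,K).$$

For $K=1$, Theorem 1 identifies the optimal parameters in the Green–Tao–Ziegler theorem. To guarantee a small error $\varepsilon$, it is necessary and sufficient to fool products of $\Theta(1/\varepsilon)$ tests with error $\exp\{-\Theta(1/\varepsilon)\}$.

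Allowing a larger model gains a factor of $\log(2K)$, and this gain stops when $\log(2K)$ reaches $n$. Hence no choice of $K$, however large as a function of $\varepsilon$, avoids the requirement $\theta\le\exp(-c/\sqrt\varepsilon)$.

The lower bound uses mixtures of product distributions whose mixing measures have matching moments. This device comes from the estimation of nonsmooth functionals (Lepski et al. 1999; Cai and Low 2011).

### 4.2 Exponential loss on the integers

**Theorem 2.** *Fix an integer $s\ge2$. In each case below, for all sufficiently large $N$, there are functions $0\le f\le\nu$ on $[N]$ such that $\mathbb Ef\ge1/3$, Assumption 2 holds with parameters $s,\theta$, and the stated conclusion holds.*

*(a) Let $\theta$ be sufficiently small in terms of $s$. Then $\nu\le2$, and every $g:[N]\to[0,1]$ satisfies*
$$\|f-g\|_u\ge c_sL^{-3/2}.$$

*(b) Let $K\ge1$, and let $\theta$ be sufficiently small in terms of $s$ and $K$. Then $\nu\le5K$, and every $g:[N]\to[0,K]$ satisfies*
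$$\|f-g\|_u\ge c_{s,K}L^{-5/2}.$$

*(c) Let $A>0$. For a suitable $\gamma=\gamma(A)>0$, let $\varepsilon$ be sufficiently small in terms of $s$ and $A$, and put $\theta=\exp(-\varepsilon^{-\gamma})$. Then every $g:[N]\to[0,\varepsilon^{-A}]$ satisfies*
$$\|f-g\|_u\ge\varepsilon.$$

Theorem 2 pairs a strong hypothesis with a weak goal. The majorant satisfies linear forms conditions of any prescribed order, yet $f$ cannot be modeled even for linear phases. Part (c) shows that a polynomial loss in density does not remove the obstruction.

The majorants are periodic functions of long sums of characters. They are analogues of the set of binary strings whose Hamming weight is divisible by a fixed odd number. That set is known to be highly uniform (Bourgain 2005; Viola and Wigderson 2008). Related symmetric distributions are used by Derksen et al. (2024) to study the limits of small-bias generators, and by Kalai et al. (2024) to build dense models for the Boolean slice.

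## 5 Case studies

### 5.1 Fourier-analytic transference

Products of the tests $n\mapsto\cos2\pi(\beta n+\beta')$ are averages of tests of the same kind. If $\|\nu-1\|_u\le\theta$, Theorem 1 therefore gives every $0\le f\le\nu$ a model $0\le g\le K$ with

$$\|f-g\|_u\le C\rho(L,K).$$

By (1) and Theorem 2(b), a negative power of $L$ is the best possible type of bound for each fixed $K$. This remains true under the restriction estimate assumed by Green (2005), because a bounded majorant satisfies that estimate by Parseval's identity.

For $K=1$, Prendiville (2017, Section 5) states the upper bound $O(L^{-3/2})$, by the method of Gowers and of Reingold et al. Theorem 2(a) shows that no larger exponent is possible. Theorem 1, however, shows that closure of the tests under products cannot by itself give an exponent larger than $1$. We therefore do not rely on that upper bound.

### 5.2 Gowers norms

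Consider the following statement, for fixed $d\ge2$. If $\nu$ is bounded and $\|\nu-1\|_{U^{2d}[N]}\le\delta$, then each $0\le f\le\nu$ has a model $0\le g\le2$ with

$$\|f-g\|_{U^d[N]}\le C_d\exp\{-(\log(1/\delta))^{c_d}\}.$$

This statement is false. Apply Theorem 2(b) with $s=4^d$ and $K=2$. By (1), we obtain majorants $\nu\le10$ for which every such model has error at least $c_d(\log(1/\delta))^{-5/2}$.

The informal summary in the introduction of Teräväinen and Wang (2026) has this form. Their precise result, Proposition 3.12, has a further hypothesis on correlations with nilsequences, which they check for the von Mangoldt function. Our example shows that some hypothesis beyond Gowers uniformity is indispensable. It makes no claim about the primes.

### 5.3 Cut norms

Let $T$ be a finite set. For $h:T^d\to\mathbb R$, the cut norm $\|h\|_\square$ is the supremum of $|\mathbb E\,h\,u_1\cdots u_d|$, where each $u_i$ takes values in $[0,1]$ and does not depend on the $i$-th coordinate. These tests are closed under products, so Theorem 1 gives models with error $C\rho(L,K)$.

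**Corollary 1.** *Fix $d\ge2$ and $K\ge1$. For all sufficiently small $\theta$, there are a finite set $T$ and symmetric functions $0\le f\le\nu$ on $T^d$ such that $\|\nu-1\|_\square\le\theta$ and*
$$\|f-g\|_\square\ge c_{d,K}L^{-5/2}\qquad\text{for every }0\le g\le K.$$

Thus the exponential dependence in the graph and hypergraph dense model theorems is necessary.

## 6 Concluding remarks

We have determined the order of the error in the general dense model theorem, as a function of the length of the products, the pseudorandomness, and the bound on the model. We have also shown that none of the three standard norms admits a polynomial or quasipolynomial version under pseudorandomness of the majorant alone. Improvements of that strength must use more information about the function being modeled, or about the majorant.

Two questions remain. For the Fourier norm with $K=1$, our results place the optimal error between $cL^{-3/2}$ and $CL^{-1}$, and we do not close this gap. It would also be useful to know how large a model must be before quasipolynomial dependence becomes possible on the integers. Theorem 2(c) shows that it must be superpolynomially large.

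## A Supplementary Materials

We use the minimax theorem in the following form (Sion 1958). If a function on a product of two convex sets is continuous and affine in each variable, and one of the sets is compact, then the supremum and infimum can be exchanged.

### A.1 Proof of Proposition 1

We have $\|h\|_{\mathcal F}=\max_{\varphi\in\mathcal C}\mathbb Eh\varphi$. By the minimax theorem,

$$\min_{0\le g\le K}\|f-g\|_{\mathcal F}=\max_{\varphi\in\mathcal C}\ \min_{0\le g\le K}\mathbb E(f-g)\varphi=\max_{\varphi\in\mathcal C}\{\mathbb Ef\varphi-K\,\mathbb E\varphi_+\}.$$

For fixed $\varphi$, the maximum of $\mathbb Ef\varphi$ over $0\le f\le\nu$ is $\mathbb E\nu\varphi_+$. It is attained at $f=\nu\,1\{\varphi>0\}$. ∎

### A.2 Proof of Proposition 2

We first construct an entire function with the required properties.

**Lemma S.1.** *Let $n\ge50$ and $\lambda=n/50$. There is an entire function $G$, real on $\mathbb R$, such that*

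$$x_+\le G(x)\le Kx_++C\rho(n,K)\quad(x\in\mathbb R),\qquad \max_{|z|\le2}|G(z)|\le C\lambda^2e^{15\lambda}.$$

*Proof.* We use the bound $|\sin u/u|\le e^{|u|}$, valid for complex $u$.

Suppose first that $K<e^{10}$. Let $Y$ have density proportional to $\{\sin(\lambda y)/(\lambda y)\}^4$, and put $G(x)=\mathbb E(x-Y)_+$. Then $\mathbb EY=0$ and $\mathbb E|Y|\le C/\lambda$. Jensen's inequality and the triangle inequality give

$$x_+\le G(x)\le x_++C/\lambda.$$

In this range of $K$ we have $1/\lambda\le C\rho(n,K)$. The function $G''$ is the density of $Y$, which extends to an entire function bounded by $C\lambda e^{8\lambda}$ on $|z|\le2$. Since $G(0)$ and $G'(0)$ are bounded, the claim follows.

Now suppose that $K\ge e^{10}$. Put

$$\sigma=\min\{\tfrac1{10}\log K,\ \lambda\},\qquad w=\frac{\sigma}{\lambda},\qquad h=\frac1{\lambda\sigma}.$$

Then $\sigma\ge1$, $h\le w\le1$, and $h\le C\rho(n,K)$. Define

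$$\kappa(z)=\Big(\frac{\sin u}{u}\Big)^6,\qquad u^2=\lambda^2z(z-w).$$

This is an entire function of $z$, because $\sin u/u$ is a power series in $u^2$. It satisfies two bounds on the real line.

* On $[0,w]$ we have $u=iv$ with $0\le v\le\sigma/2$. Hence $1\le\kappa\le e^{3\sigma}$.
* At distance $y>0$ from $[0,w]$ we have $u^2\ge\lambda^2wy=y/h$. Hence $0\le\kappa\le\min\{1,(h/y)^3\}$.

We also note that

$$\int_0^\infty\min\{1,(h/y)^3\}\,dy=\tfrac32h,\qquad\int_0^\infty y\min\{1,(h/y)^3\}\,dy=\tfrac32h^2.$$

Set

$$G(x)=h+\frac1h\int_{\mathbb R}(x-y)_+\,\kappa(y)\,dy.$$

This function is nondecreasing, and $h\le G(x)\le\frac52h$ for $x\le0$. For $x\ge h$ we have $G'(x)\ge h^{-1}\int_0^h\kappa\ge1$. Together with $G\ge h$, this gives $G(x)\ge x_+$ everywhere. In the other direction,

$$G'(x)\le\frac1h\int_{\mathbb R}\kappa\le3+\sigma^2e^{3\sigma}\le e^{10\sigma}\le K.$$

Thus $G(x)\le Kx_++\frac52h$.

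Finally, $G''=\kappa/h$ is entire. On $|z|\le2$ we have $|u|\le\sqrt6\,\lambda$, so $|G''|\le\lambda^2e^{15\lambda}$. Since $G(0)\le\frac52$ and $0\le G'(0)\le\frac32$, the growth bound follows. ∎

*Proof of Proposition 2(a).* Note that $\rho(n,K)\ge n^{-2}$. If $n<50$, take $P=1$.

Otherwise, let $G$ be as in Lemma S.1. By Cauchy's estimate, its $j$-th Taylor coefficient at the origin has absolute value at most $Cn^2e^{0.3n}2^{-j}$. Its Taylor polynomial of degree $n$ therefore differs from it on $[-1,1]$ by at most

$$\tau=Cn^2e^{0.3n}2^{-n}\le C'n^{-2}.$$

Let $P$ be this Taylor polynomial plus $\tau$. Then (2) holds with $\eta\le C\rho(n,K)$. The coefficients of $P$ have absolute sum at most $Cn^2e^{0.3n}\le C'e^{n/2}$. ∎

For part (b) we use four classical facts (Borwein and Erdélyi 1995; Ransford 1995). In the first three, $Q$ is a real polynomial of degree at most $n$ with $|Q|\le M$ on $[-1,1]$.

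1. *Chebyshev's inequality.* For $y\ge0$, $|Q(1+y)|\le M\,T_n(1+y)\le Me^{n\sqrt{2y}}$, where $T_n$ is the Chebyshev polynomial.
2. *Bernstein's inequality.* For $|x|<1$, $|Q'(x)|\le nM/\sqrt{1-x^2}$.
3. *The Bernstein–Walsh inequality.* For complex $z$, $|Q(z)|\le M(|z|+\sqrt{1+|z|^2})^n\le Me^{n|z|}$.
4. *The two-constants theorem.* Let $H$ be entire, with $|H|\le1$ on $[-r,0]$ and $|H|\le B$ on $|z|=r$, where $B\ge1$. Then, for $0<x<r$,
$$\log|H(x)|\le\frac4\pi\arctan\big(\sqrt{x/r}\big)\log B.$$

The factor in the last inequality is the harmonic measure of the circle in the slit disc. It is computed by mapping that domain to a half-disc with $z\mapsto\sqrt{z/r}$.

*Proof of Proposition 2(b).* By (2), $0\le P\le\eta$ on $[-1,0]$. Since $P(1)\ge1$, we must have $\eta>0$. We may assume that $\eta\le1/2$, so that

$$P(2\eta)\ge2\eta.\tag{S.1}$$

Chebyshev's inequality, rescaled to $[-1,0]$, gives $2\le\exp(n\sqrt{8\eta})$. Thus $\eta\ge c/n^2$, which proves the claim when $\log(2K)\ge n$.

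Now let $b=\log(2K)<n$, and note that $b\ge\log2$. Suppose for a contradiction that $\eta<c_0/(nb)$, where $c_0$ is a small absolute constant. In particular, we may assume that $\eta\le1/(8n)$.

Consider the polynomial $Q(x)=\{P(x)-P(0)\}/x$, and let $M=\max_{[-1,1]}|Q|$. By (2), $|Q(x)|\le K+1$ when $\eta\le|x|\le1$. By Bernstein's inequality, $|Q'|\le2nM$ on $[-\eta,\eta]$. Hence

$$M\le K+1+2n\eta M\le2K+M/4,$$

and so $M\le3K$.

Put $R=A_0b^2$, where $A_0$ is an absolute constant so large that, for every $b\ge\log 2$,

$$R>2\qquad\text{and}\qquad\frac{2\{b+\log(2R)\}}{\sqrt R}\le\frac14.$$

Take $c_0\le\min\{1/A_0,\ 1/(8\sqrt{A_0})\}$. Then $r=R\eta\le A_0c_0b/n\le1$, so $|P/\eta|\le1$ on $[-r,0]$. On the circle $|z|=r$, the Bernstein–Walsh inequality for $Q$ gives

$$|P(z)/\eta|\le1+3KRe^{nR\eta}\le4KRe^{nR\eta}.$$

Apply the two-constants theorem to $P/\eta$ at $x=2\eta$. Using (S.1) and $\frac4\pi\sqrt2\le2$, we obtain

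$$\log2\le\frac2{\sqrt R}\{b+\log(2R)+nR\eta\}\le\frac14+2\sqrt{A_0}\,bn\eta\le\frac12.$$

This is a contradiction. ∎

### A.3 Proof of Theorem 1

*Upper bound.* Let $n_0=\lfloor n\rfloor\ge n/2$, and take $P$ from Proposition 2(a) with degree at most $n_0$. Let $\varphi\in\mathcal C$ and $0\le j\le n_0$. The function $\varphi^j$ lies in the closed convex hull of the products of $j$ tests and their negatives. Since $n_0\le k$, Assumption 1 gives $|\mathbb E(\nu-1)\varphi^j|\le\theta$.

Using $\nu\ge0$, both inequalities in (2), and $\theta\le e^{-n_0}$, we get

$$\mathbb E\nu\varphi_+\le\mathbb E\nu P(\varphi)\le\mathbb EP(\varphi)+Ce^{-n_0/2}\le K\,\mathbb E\varphi_++C\rho(n_0,K).$$

Since $\rho(n_0,K)\le4\rho(n,K)$, Proposition 1 gives the upper bound.

For the lower bound, we dualize Proposition 2(b).

**Lemma S.2.** *For every integer $n_1\ge1$, there are probability measures $\mu_0,\mu_1$ on $[-1,1]$ with the same moments up to order $n_1$ such that*

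$$\int x_+\,d\mu_1-K\int x_+\,d\mu_0\ge c\rho(n_1,K).$$

*Proof.* For a polynomial $P$ of degree at most $n_1$ and probability measures $\mu_0,\mu_1$, put

$$\Phi(P;\mu_0,\mu_1)=\int(x_+-P)\,d\mu_1+\int(P-Kx_+)\,d\mu_0.$$

Its maximum over the two measures is

$$\eta(P)=\max_{[-1,1]}(x_+-P)+\max_{[-1,1]}(P-Kx_+).$$

The polynomial $P+\max_{[-1,1]}(x_+-P)$ satisfies (2) with $\eta=\eta(P)$. By Proposition 2(b), $\eta(P)\ge c\rho(n_1,K)$.

The pairs of measures form a weakly compact convex set. By the minimax theorem, some pair has $\inf_P\Phi\ge c\rho(n_1,K)$. This infimum is finite only if the moments of the two measures agree up to order $n_1$. Taking $P=0$ gives the stated inequality. ∎

*Lower bound.* Put $n_1=\min\{k,\lceil2L\rceil+2\}$, so that $n_1\le5n$. Take $\mu_0,\mu_1$ from Lemma S.2, and let $\eta_0=c\rho(n_1,K)$ be the bound in that lemma.

For $i\in\{0,1\}$, define a distribution $Q_i$ on $\{-1,1\}^m$ as follows. Draw $x$ from $\mu_i$, and then draw $y_1,\dots,y_m$ independently with mean $x/2$. Both distributions have full support. Let the tests be $1,y_1,\dots,y_m$.

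A product of $k$ tests reduces to a product of $j\le k$ distinct coordinates. Its mean under $Q_i$ is $2^{-j}\int x^j\,d\mu_i$. If $j\le n_1$, the two means agree. If $n_1<j\le k$, then $n_1=\lceil2L\rceil+2$, and the means differ by at most $2^{1-j}\le2^{-n_1}\le\theta/4$.

Let $\varphi=m^{-1}\sum_ly_l$. Given $x$, we have $\mathbb E|\varphi-x/2|\le m^{-1/2}$. For large $m$, it follows that

$$\mathbb E_{Q_1}\varphi_+-K\,\mathbb E_{Q_0}\varphi_+\ge\frac{\eta_0}2-\frac{K+1}{\sqrt m}>\frac{\eta_0}4.$$

Replace $Q_0$ by a sufficiently close distribution $Q_0'$ with positive rational probabilities. The last strict inequality still holds, and the means of the products still differ by less than $\theta$. Form $X$ by repeating each $y\in\{-1,1\}^m$ in proportion to $Q_0'(y)$, and put $\nu=Q_1/Q_0'$.

Then $\mathbb E\nu=1$, Assumption 1 holds, and $\mathbb E(\nu-K)\varphi_+>\eta_0/4$. Since $\rho(n_1,K)\ge\rho(n,K)/25$, Proposition 1 gives the lower bound. ∎

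### A.4 Proof of Theorem 2

We construct the examples on a torus and then transfer them to $[N]$. Let $\mathbb T=\mathbb R/\mathbb Z$. Let $q\ge2$ and $r\ge1$ be integers, and let $m\ge2$ be even. For $x\in\mathbb T^{r\times m}$, put

$$S_b(x)=\sum_{l=1}^m\cos(2\pi x_{bl}),\qquad b=1,\dots,r.$$

Call a function $V:\mathbb T^{r\times m}\to[0,\infty)$ *admissible* if

$$V=\sum_{j\in\mathbb Z^r,\ \|j\|_\infty<q}a_j\,e\Big(\frac{j_1S_1+\dots+j_rS_r}{4sq}\Big),\qquad a_0=1,\qquad\sum_j|a_j|\le q^r.$$

Define

$$\theta_0=q^{rs}\exp\Big(-\frac{m}{4s^2q^2}\Big).$$

All integrals over tori are taken with respect to Haar probability measure.

**Lemma S.3.** *Let $V$ be admissible. Let $\psi_1,\dots,\psi_p$, with $1\le p\le s$, be nonzero and pairwise non-proportional integer linear forms in $D$ variables. For all shifts $z_1,\dots,z_p\in\mathbb T^{r\times m}$,*

$$\Big|\int_{(\mathbb T^{r\times m})^D}\prod_{i=1}^p\{V(\psi_i(\mathbf x)+z_i)-1\}\,d\mathbf x\Big|\le\theta_0.$$

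*Proof.* Expand the product. The terms are indexed by nonzero vectors $j^{(1)},\dots,j^{(p)}$, and their coefficients have absolute sum at most $q^{rs}$. The integral of each term factors over the coordinates $(b,l)$. The factor for $(b,l)$ is $\mathbb E\,e(W)$, where $y$ is uniform on $\mathbb T^D$ and

$$W=\frac1{4sq}\sum_{i=1}^pj^{(i)}_b\cos2\pi\{\psi_i(y)+(z_i)_{bl}\}.$$

Every factor has modulus at most one.

Choose $b$ with $j_b^{(1)}\ne0$. By the hypothesis on the forms, the $p$ cosines have mean zero, have variance $1/2$, and are pairwise orthogonal. Thus $v=\operatorname{Var}W\ge1/(32s^2q^2)$. Also $|W|\le1/4$.

Let $W'$ be an independent copy of $W$. Since $1-\cos2\pi u\ge8u^2$ for $|u|\le1/2$,

$$|\mathbb E\,e(W)|^2=\mathbb E\cos2\pi(W-W')\le1-16v.$$

Hence each of the $m$ factors in block $b$ has modulus at most $\exp\{-1/(4s^2q^2)\}$. The lemma follows. ∎

**Lemma S.4.** *Let $V$ be admissible, with $\theta_0\le1/10$. Let $\varphi$ be a real trigonometric polynomial on $\mathbb T^{r\times m}$ whose Fourier coefficients have absolute sum at most one. Suppose that*

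$$\Gamma=\int(V-K)\varphi_+>0.$$

*Then, for all large $N$, there are $0\le f\le\nu\le\max V$ on $[N]$ such that $\mathbb Ef\ge1/3$, Assumption 2 holds with parameters $s,2\theta_0$, and $\|f-g\|_u\ge\Gamma/3$ for every $0\le g\le K$.*

*Proof.* Choose $\alpha\in\mathbb R^{r\times m}$ whose entries, together with $1$, are linearly independent over $\mathbb Q$. Put $\nu(n)=V(n\alpha)$.

For every continuous function $H$ on $(\mathbb T^{r\times m})^D$,

$$\frac1{(2N+1)^D}\sum_{\mathbf n\in\Omega\cap\mathbb Z^D}\Big\{H(n_1\alpha,\dots,n_D\alpha)-\int H\Big\}\longrightarrow0,\tag{S.2}$$

uniformly over convex $\Omega\subseteq[-N,N]^D$. Indeed, for a nontrivial character $H$, there is a coordinate direction in which every line sum is a geometric series with a fixed ratio different from one. The left side is then $O(1/N)$. The general case follows by uniform approximation. The convergence is also uniform when $H$ ranges over a compact set of continuous functions.

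Assumption 2 involves finitely many systems of linear parts. The constant terms enter only as shifts $z_i$, and the integrands in Lemma S.3 form a compact set as these shifts vary. Thus Lemma S.3 and (S.2) give Assumption 2 with error $2\theta_0$ for large $N$.

Define

$$f(n)=\begin{cases}\nu(n),&n\text{ odd},\\ \nu(n)\,1\{\varphi(n\alpha)>0\},&n\text{ even}.\end{cases}$$

The sequence $n\alpha$ is equidistributed along the odd integers and along the even integers. Lemma S.3 with one form gives $\int V\ge9/10$. Hence $\mathbb Ef\ge1/3$ for large $N$.

Put $\varphi^*(n)=\varphi(n\alpha)\{1+e(n/2)\}/2$. This is a combination of linear phases whose coefficients have absolute sum at most one. It vanishes on the odd integers. For every $0\le g\le K$, therefore,

$$\|f-g\|_u\ge\mathbb E(f-g)\varphi^*\ge\frac1N\sum_{\substack{n\in[N]\\ n\text{ even}}}\{V(n\alpha)-K\}\,\varphi(n\alpha)_+.$$

The right side does not depend on $g$, and it tends to $\Gamma/2$. ∎

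It remains to choose $V$ and $\varphi$. The next lemma treats $K=1$.

**Lemma S.5.** *Let $r=1$, $q=2$, and $\omega=\pi/(4s)$. Write $S=S_1$. Then $V=1-\cos(\omega S)$ is admissible. If $m$ is large in terms of $s$, the function $\varphi=S/m$ satisfies*

$$\int(V-1)\varphi_+\ge cm^{-3/2}.$$

*Proof.* Admissibility is immediate. Regard $S$ as a random variable. It is symmetric, so

$$\int(V-1)\varphi_+=-\frac1{2m}\,\mathbb E\{|S|\cos(\omega S)\}.$$

Its characteristic function is $\chi=J^m$, where $J(t)=\int_0^1\cos(t\cos2\pi y)\,dy$. Since $m$ is even, $\chi\ge0$. From the identity $|S|=\frac2\pi\int_0^\infty(1-\cos tS)\,t^{-2}\,dt$ and Fubini's theorem,

$$-\mathbb E\{|S|\cos(\omega S)\}=\frac2\pi\int_0^\infty\Big\{\frac{\chi(\omega+t)+\chi(\omega-t)}2-\chi(\omega)\Big\}\frac{dt}{t^2}.\tag{S.3}$$

The variable $\cos2\pi y$ has a density, so $|J|\le\zeta$ on $[\omega/2,3\omega/2]$ for some $\zeta=\zeta(s)<1$. Since $|J'|,|J''|\le1$, we have $|\chi''|\le m^2\zeta^{m-2}$ on that interval. By Taylor's theorem, the range $0<t\le\omega/2$ contributes at least $-Cm^2\zeta^{m-2}$ to (S.3).

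On $t>\omega/2$, the term $-\chi(\omega)$ contributes at least $-C\zeta^m/\omega$, and the other terms are nonnegative. Moreover, $J(u)\ge1-u^2/4$, so $\chi(u)\ge3/4$ for $|u|\le m^{-1/2}$. The term $\chi(\omega-t)/2$ on the range $\omega\le t\le\omega+m^{-1/2}$ therefore contributes at least $cm^{-1/2}$. This dominates the negative contributions when $m$ is large. ∎

For larger $K$, we use a test that is positive only where the majorant is large.

**Lemma S.6.** *Define*

$$F(u)=\sum_{|j|<q}\Big(1-\frac{|j|}q\Big)e\Big(\frac{ju}{4sq}\Big),\qquad V=\prod_{b=1}^rF(S_b),\qquad\varphi=\frac{1-\sum_{b=1}^rS_b^2}{1+rm^2}.$$

*Then $V$ is admissible, $V\le q^r$, and the Fourier coefficients of $\varphi$ have absolute sum at most one. If $K\le\frac12(q/2)^r$, then*

$$\int(V-K)\varphi_+\ge c_r\Big(\frac q{\sqrt m}\Big)^rm^{-2}.$$

*Proof.* The function $F$ is a rescaled Fejér kernel. It is nonnegative, and its coefficients are positive with sum $q$. This gives the claims about $V$. The coefficients of $S_b$ have absolute sum $m$, so those of $S_b^2$ have absolute sum at most $m^2$. This gives the claim about $\varphi$.

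If $\varphi>0$, then $|S_b|<1$ for every $b$. Each phase in $F(S_b)$ then has angle at most $\pi/(2s)\le\pi/4$. Hence $F(S_b)\ge q/2$, and

$$V-K\ge\tfrac12(q/2)^r\qquad\text{wherever }\varphi>0.\tag{S.4}$$

We next bound $\int\varphi_+$ from below. Let $\tau=(2r)^{-1/2}$. By symmetry, $S_b$ has the distribution of $S'-S''$, where $S'$ and $S''$ are independent sums of $m/2$ cosines. Since $\operatorname{Var}S'=m/4$, the variable $S'$ lies in $[-\sqrt m,\sqrt m]$ with probability at least $3/4$. Cover this interval by at most $3\sqrt m/\tau$ disjoint intervals of length $\tau$. By the Cauchy–Schwarz inequality, $S'$ and $S''$ fall in the same one with probability at least

$$\frac{(3/4)^2}{3\sqrt m/\tau}\ge\frac{\tau}{6\sqrt m}.$$

Thus $\Pr(|S_b|\le\tau)\ge\tau/(6\sqrt m)$. The $r$ blocks are independent, and $\sum_bS_b^2\le1/2$ when all $|S_b|\le\tau$. Therefore

$$\int\varphi_+\ge\frac1{2(1+rm^2)}\Big(\frac{\tau}{6\sqrt m}\Big)^r.$$

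Combining this with (S.4) proves the lemma. ∎

*Proof of Theorem 2.* In each part we apply Lemma S.4.

(a) Use Lemma S.5, and let $m$ be the smallest even integer with $2\theta_0\le\theta$. Then $m\le C_sL$, and $m\to\infty$ as $\theta\to0$. We have $V\le2$ and $\Gamma\ge c_sL^{-3/2}$.

(b) Use Lemma S.6 with $r=1$ and $q=\lceil4K\rceil$. Let $m$ be the smallest even integer with $2\theta_0\le\theta$, so that $m\le C_{s,K}L$. We have $V\le q\le5K$ and $\Gamma\ge c_{s,K}L^{-5/2}$.

(c) Fix an integer $r>10A$, and put $\gamma=1/(10r)$. Use Lemma S.6 with

$$\ell=\lfloor\varepsilon^{-\gamma}\rfloor,\qquad q=\ell^r,\qquad m=2q^2\ell^2,\qquad K=\varepsilon^{-A}.$$

For small $\varepsilon$, the condition on $K$ holds because $\frac12(q/2)^r\ge c_r\varepsilon^{-r/10}\ge\varepsilon^{-A}$. The gap satisfies

$$\Gamma\ge c_r\ell^{-5r-4}\ge c_r\ell^{-9r}\ge c_r\varepsilon^{9/10}\ge3\varepsilon.$$

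Finally,

$$2\theta_0=2\ell^{r^2s}\exp\{-\ell^2/(2s^2)\}\le\exp(-\varepsilon^{-\gamma}).$$

This proves all three parts. ∎

### A.5 Proof of Corollary 1

Take $V$ and $\varphi$ from Lemma S.6 with $s=2^d$, $r=1$, and $q=\lceil4K\rceil$. Choose an even $m\le C_{d,K}L$ such that $2\theta_0\le\theta^{2^d}$. Then $\Gamma=\int(V-K)\varphi_+\ge c_{d,K}L^{-5/2}$.

Let $T=(M^{-1}\mathbb Z/\mathbb Z)^m$, with $M$ large. For $\mathbf x\in T^d$, write $\Sigma=x_1+\dots+x_d$, and put

$$\nu(\mathbf x)=V(\Sigma),\qquad f(\mathbf x)=V(\Sigma)\,1\{\varphi(\Sigma)>0\}.$$

Applying the Cauchy–Schwarz inequality $d$ times gives the standard bound

$$\|\nu-1\|_\square^{2^d}\le\mathbb E\prod_{\omega\in\{0,1\}^d}\big\{V(x_1^{\omega_1}+\dots+x_d^{\omega_d})-1\big\},$$

where the $2d$ variables $x_i^0,x_i^1$ are independent and uniform on $T$. As $M\to\infty$, the right side tends to an integral covered by Lemma S.3. Hence $\|\nu-1\|_\square\le\theta$ for large $M$.

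A character of $\Sigma$ is a product of $d$ unimodular functions, each depending on one coordinate. Each of these is a combination of four $[0,1]$-valued functions with coefficients $\pm1,\pm i$. Since $d\ge2$, a function of $x_j$ does not depend on $x_{j+1}$, with indices taken modulo $d$. It follows that $|\mathbb E\,h\,\varphi(\Sigma)|\le4^d\|h\|_\square$ for every $h$.

For large $M$ and every $0\le g\le K$, we conclude that

$$4^d\|f-g\|_\square\ge\mathbb E(f-g)\varphi(\Sigma)\ge\mathbb E\{V(\Sigma)-K\}\varphi(\Sigma)_+\ge\Gamma/2.\qquad∎$$
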